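\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[left=20mm,right=20mm,top=25mm,bottom=30mm]{geometry}
\setlist[enumerate]{topsep=0em,itemsep=0em,label=$(\alph*)$}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rep}{rep}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{theoremN}{Theorem}
\newtheorem*{corollaryN}{Corollary}
\newtheorem*{conjectureN}{Ideal Generation Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

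\begin{document}

\title{Generators of ideals of general points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D02, 14N05, 16G20}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic,
$S=k[x_0,\dots,x_n]$, and $I\subseteq S$ the ideal of $s\geq n+1$ general
points of $\PP^n$. We prove that the multiplication map
$S_1\otimes I_d\to I_{d+1}$ is injective or surjective for every $d$. This is
the Ideal Generation Conjecture of Geramita and Orecchia. It determines the
number and the degrees of the minimal generators of $I$. For example, $I$ is
generated by quadrics if and only if $3s\leq (n+1)(n+2)$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field, $n\geq 1$ and $S=k[x_0,\dots,x_n]$.
Let $I\subseteq S$ be the homogeneous ideal of $s\geq n+1$ general points of
$\PP^n$. Its Hilbert function is $\dim I_d=\max\{0,\binom{n+d}{d}-s\}$. To
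count the generators of $I$ one also needs the rank of one multiplication map.
The following prediction goes back to Geramita and Orecchia \cite{GO}.

\begin{conjectureN}
The map $S_1\otimes I_d\to I_{d+1}$ has maximal rank for every $d$.
\end{conjectureN}

The conjecture was proved for $n=2$ in \cite{GM,GGR}, for $n=3$ by Ballico
\cite{Ba} and for $n=4$ by Walter \cite{Wa}. Hirschowitz and Simpson \cite{HS}
proved it when $s$ is very large compared with $n$. It is the first step of
Lorenzini's Minimal Resolution Conjecture \cite{Lo}. The last step of that
conjecture is a theorem \cite{TV,La}, whereas intermediate steps can fail
\cite{EPSW}. For quadrics, Conca, Trung and Valla \cite{CTV} showed that $S/I$
is Koszul, and hence quadratic, if $s\leq 1+n+n^2/4$. The conjecture predicts
quadratic generation up to $s=(n+1)(n+2)/3$. An argument for all $n$ by the
Horace method was proposed in \cite{Ma}, but the conjecture has continued to be
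treated as open (see \cite{GKT}). We do not use \cite{Ma} or any of the known
cases.

The spaces $I_d$ and $I_{d+1}$, with the multiplications by $x_0,\dots,x_n$,
form a representation of the Kronecker quiver $\Gamma_{n+1}$. Our plan resembles the
one that Bissinger \cite[\S2]{Bi} uses to bound generic ranks of Kronecker
representations. A rank estimate passes through filtrations by the Snake
Lemma. Restriction to fewer arrows gives an induction, and a few small
representations remain to be examined directly. We work with the space
of linear syzygies and obtain:

\begin{theoremN}
Let $n\geq1$, $d\geq 2$ and $s\geq 0$, and let $I$ be the ideal of a general
set $X$ of $s$ points of $\PP^n$. The following statements hold in every
characteristic.
\begin{enumerate}
\item The kernel of $S_1\otimes I_d\to I_{d+1}$ has dimension
$\max\{0,\,d\binom{n+d}{d+1}-ns\}$.
\item The map $S_1\otimes I_d\to I_{d+1}$ has maximal rank.
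\item The map $H^0(\Omega_{\PP^n}(d+1))\to H^0(\Omega_{\PP^n}(d+1)|_X)$ has
maximal rank.
\end{enumerate}
\end{theoremN}

\noindent This settles the conjecture, and the generators can be read off:

\begin{corollaryN}
Let $s\geq n+1$ and let $d$ be minimal with $s<\binom{n+d}{d}$. The ideal of
$s$ general points of $\PP^n$ is minimally generated by $\binom{n+d}{d}-s$
forms of degree $d$ and $\max\{0,\,ns-d\binom{n+d}{d+1}\}$ forms of degree
$d+1$.
\end{corollaryN}

For $d=2$ we divide the arrows into blocks of size $2$ and $3$. This gives a
filtration whose factors involve at most three blocks. The decomposition is
modelled on the treatment of cubics by Brambilla and Ottaviani \cite{BO}. We
settle the factors by hand, using an elliptic curve, rational curves and a grid
of points in the plane.

For $d\geq3$ we remove one arrow at a time. Geometrically this is Hirschowitz's
Horace method \cite{Hi}, and we also need its differential form for vector
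bundles \cite{HS,La}. The differential step leaves a condition at one point
that depends on all the points placed on the hyperplane. We control it by
putting some of the remaining points on concurrent lines and using the symmetry
between the points on the hyperplane. This argument has no lower bound on $d$
in terms of $n$.

\section{Preliminaries}

\subsection{Kronecker representations and linear syzygies}

A representation $M\in\rep(\Gamma_r)$ consists of finite-dimensional vector
spaces $M_1,M_2$ and $r$ linear maps $M_1\to M_2$. Their sum is a map
$\Psi_M\colon M_1^r\to M_2$. By the Snake Lemma, $M\mapsto\ker\Psi_M$ is left
exact.

For a closed subset $X\subseteq\PP^n$ let $I(X)$ be its radical homogeneous
ideal, with $I(\emptyset)=S$. For the representation $M$ of $\Gamma_{n+1}$
given by $I(X)_d$, $I(X)_{d+1}$ and the multiplications by $x_0,\dots,x_n$, we
write
\[
\Syz_d(X):=\ker\Psi_M=
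\Bigl\{(f_0,\dots,f_n)\in I(X)_d^{\,n+1}\Bigm|\sum_i x_if_i=0\Bigr\}.
\]
We also view its elements as tensors $\sum x_i\otimes f_i\in S_1\otimes S_d$. We
put
\[
h(n,d):=\dim\Syz_d(\emptyset)=d\binom{n+d}{d+1}.
\]
Direct computation gives
\begin{equation}\label{eq:h}
\frac{h(n,d)}{n}=\frac{d}{d+1}\binom{n+d}{d},\qquad
h(n,d)=h(n-1,d)+n\binom{n+d-1}{d-1}.
\end{equation}

\subsection{General points}

We often use that $t$ general points impose $\min\{t,\dim U\}$ conditions on
any given space $U$ of forms of the same degree.

The value of $f\in\Syz_d(\emptyset)$ at a vector $p\in k^{n+1}\setminus\{0\}$
lies in the hyperplane $\sum p_iz_i=0$. Thus a point imposes at most $n$
conditions on $\Syz_d(\emptyset)$. Since $\Syz_d(X\cup\{p_1,\dots,p_s\})$ is
the kernel of an evaluation map on the fixed space $\Syz_d(X)$, its dimension
is upper semicontinuous in $(p_1,\dots,p_s)$.

\begin{definition}
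We say that $\cP(n,d)$ holds if, for every $s\geq0$, a general set
$X\subseteq\PP^n$ of $s$ points satisfies
$\dim\Syz_d(X)=\max\{0,h(n,d)-ns\}$.
\end{definition}

\begin{lemma}\label{lem:two}
Suppose that for each $s\in\{\lfloor h(n,d)/n\rfloor,\lceil h(n,d)/n\rceil\}$
there is a set $X$ of $s$ points with
$\dim\Syz_d(X)\leq\max\{0,h(n,d)-ns\}$. Then $\cP(n,d)$ holds.
\end{lemma}

\begin{proof}
The opposite inequality holds for every set of $s$ points. By semicontinuity,
equality holds for general sets of the two given sizes. Adding points preserves
the vanishing of $\Syz_d(X)$, and deleting a point increases its dimension by
at most $n$.
\end{proof}

On $\PP^1$ the syzygies are the pairs $(x_1g,-x_0g)$ with $g\in S_{d-1}$, so
$\cP(1,d)$ holds.

\subsection{Restriction to fewer arrows}

Let $n\geq2$, $H:=\{x_0=0\}$ and $\bar S:=S/(x_0)=k[x_1,\dots,x_n]$. A bar
denotes restriction to $H$. For $T\subseteq H$ we write $\Syz^H_d(T)$ for the
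syzygy space formed in $H\cong\PP^{n-1}$. It belongs to a representation of
$\Gamma_n$. Define
\[
\mu\colon S_{d-1}^{\,n}\to\bar S_d,\qquad
(g_1,\dots,g_n)\mapsto\sum_{i=1}^n x_i\bar g_i,
\]
and, for $W\subseteq S_{d-1}$ and $T\subseteq H$, let
\[
K(W,T):=\{g\in W^n\mid \mu(g)\text{ vanishes on }T\}.
\]

\begin{lemma}\label{lem:restrict}
Let $Y\subseteq\PP^n$ be a closed subset with no component in $H$, and put
$W:=I(Y)_{d-1}$.
\begin{enumerate}
\item Let $T\subseteq H$ be a finite set containing $Y\cap H$. The map
$f\mapsto\bar f:=(\bar f_1,\dots,\bar f_n)$ sends $\Syz_d(T\cup Y)$ to
$\Syz_d^H(T)$. If $\bar f=0$, then $f_i=x_0g_i$ for $i\geq1$ with
$g\in K(W,T)$, and $g$ determines $f$. In particular,
\[
\dim\Syz_d(T\cup Y)\leq\dim\Syz^H_d(T)+\dim K(W,T).
\]
\item If $\Syz_{d-1}(Y)=0$ and $T\subseteq H$ is a general set of $t$ points,
then $\dim K(W,T)=\max\{0,n\dim W-t\}$.
\end{enumerate}
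\end{lemma}

\begin{proof}
$(a)$ Reducing $\sum x_if_i=0$ modulo $x_0$ gives the first claim. Let
$\bar f=0$ and write $f_i=x_0g_i$ for $i\geq 1$. Each $g_i$ vanishes on
$Y\setminus H$, hence on $Y$. Moreover $f_0=-\sum_{i\geq1}x_ig_i$, so $g$
determines $f$ and $\mu(g)=-\bar f_0$ vanishes on $T$.

$(b)$ Let $g\in W^n$ with $\mu(g)=0$. Then $\sum_{i\geq1}x_ig_i=-x_0g_0$ for
some $g_0\in S_{d-1}$. As before $g_0$ vanishes on $Y$, so
$(g_0,\dots,g_n)\in\Syz_{d-1}(Y)=0$. Hence $\mu$ identifies $W^n$ with a space
of forms on $H$, and the claim follows.
\end{proof}

\section{Syzygies of quadrics}

In this section we prove $\cP(n,2)$ for all $n\geq1$. Choose a decomposition
\[
V:=S_1=V_1\oplus\dots\oplus V_m,\qquad \dim V_i\in\{2,3\},
\]
in which at most two summands have dimension $2$. We call the $V_i$
\textsf{blocks}. For $J\subseteq\{1,\dots,m\}$, let $\Lambda_J\subseteq\PP^n$
be the common zero set of the blocks $V_j$ with $j\notin J$. We choose general
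finite sets $X_i\subseteq\Lambda_{\{i\}}$ and
$X_{ij}\subseteq\Lambda_{\{i,j\}}$ of the following sizes, where
$\tau\in\{2,3\}$ is fixed:
\[
\begin{array}{c|cc}
\dim V_i&3&2\\\hline |X_i|&4&2
\end{array}
\qquad\qquad
\begin{array}{c|ccc}
\{\dim V_i,\dim V_j\}&\{3,3\}&\{2,3\}&\{2,2\}\\\hline |X_{ij}|&6&4&\tau
\end{array}
\]
The quadrics on $\Lambda_{\{i\}}$ through $X_i$ are spanned by two conics
without a common factor, or by a single binary quadric. In either case they
have no linear syzygy.

\subsection{Two blocks}

Suppose that $V=A\oplus B$ consists of two blocks. Then $S$ and $V\otimes S_2$
are bigraded. For $U\subseteq S_2$, let $\Syz^\circ(U)$ be the space of
elements of $\ker(V\otimes U\to S_3)$ whose components in $A\otimes\Sym^2A$ and
in $B\otimes\Sym^2B$ are zero.

\begin{lemma}\label{lem:pairs}
Let $U=I(X_1\cup X_2\cup X_{12})_2$. Then $\Syz^\circ(U)=0$, unless
$\dim A=\dim B=2$ and $\tau=2$. In that case $\dim\Syz^\circ(U)\leq2$.
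\end{lemma}

\begin{proof}
Let first $\dim A=\dim B=2$. Up to a change of coordinates we have $4+\tau$
general points of $\PP^3$. Six of them lie on a twisted cubic $R$. The quadrics
through these six are spanned by $I(R)_2$ and one further quadric. Since $I(R)$
is prime and contains no linear form, that quadric has coefficient zero in
every linear syzygy. In suitable coordinates the linear syzygies of $I(R)_2$
are spanned by $(\Delta_1,\Delta_2,\Delta_3,0)$ and
$(0,\Delta_1,\Delta_2,\Delta_3)$, where the $\Delta_i$ are the signed minors
that define $R$. These two vectors are independent at every point outside $R$.
This proves the claim for both values of $\tau$.

Now let $\dim B=3$. For subspaces $\cQ\subseteq\Sym^2A$ and
$\cQ'\subseteq\Sym^2B$ of dimensions $\dim A-1$ and $2$, and a tuple $X_{12}$
of points, put
\[
U(\cQ,\cQ',X_{12}):=\{Q\in I(X_{12})_2\mid Q_{(2,0)}\in\cQ,\ Q_{(0,2)}\in\cQ'\}.
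\]
The vanishing of $\Syz^\circ$ of this space is the injectivity of a linear map
that varies algebraically with $(\cQ,\cQ',X_{12})$. It is therefore an open
condition. General $\cQ$ and $\cQ'$ are the spaces of quadrics through general
$X_1$ and $X_2$. Thus one example suffices.

We take $A=H^0(C,L)$ and $B=H^0(C,M)$, with the following data.
\begin{itemize}
\item If $\dim A=3$, then $C$ is an elliptic curve, $L\not\cong M$ are line
bundles of degree $3$, and $N=\cO_C$.
\item If $\dim A=2$, then $C=\PP^1$, $L=N=\cO(1)$ and $M=\cO(2)$.
\end{itemize}
Tensor products of line bundles are written as products. We use the
base-point-free pencil trick: if $W\subseteq H^0(F)$ is a base-point-free
pencil, the kernel of $W\otimes H^0(G)\to H^0(FG)$ is $H^0(GF^{-1})$. The maps
\[
\Sym^2A\to H^0(L^2),\qquad A\otimes B\to H^0(LM),\qquad \Sym^2B\to H^0(M^2)
\]
are surjective. For the middle one on the elliptic curve, this follows from the
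pencil trick and $H^0(ML^{-1})=0$. Let $P\subseteq A\otimes B$ be its kernel.

Choose $u\in H^0(LN)$ and $v\in H^0(MN)$ without common zeros. Choose a general
reduced divisor $D$ of degree $|X_{12}|=h^0(LM)$. It avoids the zeros of $uv$,
and
\begin{equation}\label{eq:D}
H^0(LM(-D))=0,\qquad H^0(M^{-2}N^{-1}(D))=0.
\end{equation}
Indeed, both bundles are general of degree $0$ in the elliptic case, and have
degree $-1$ in the rational case. The assignment $a\mapsto av$, $b\mapsto bu$
for $a\in A$, $b\in B$ defines a ring homomorphism
\[
\phi\colon S\to\bigoplus_{j\geq0}H^0((LMN)^j)
\]
and a morphism $C\to\PP^n$. Let $X_{12}$ be the image of $D$. By \eqref{eq:D},
the elements of $A\otimes B$ that vanish on $X_{12}$ are exactly those of $P$.

Let $(w_\alpha)$ be a basis of a base-point-free subspace of $H^0(LN^{-1})$ of
dimension $\dim A-1$. Choose $q_\alpha\in\Sym^2A$ lifting $uw_\alpha$ and
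$b_\alpha\in A\otimes B$ lifting $-vw_\alpha$. Then
$Q_\alpha:=q_\alpha+b_\alpha$ satisfies $\phi(Q_\alpha)=0$, and the $q_\alpha$
are linearly independent.

Let $w_1',w_2'$ span a base-point-free pencil in $H^0(LM^2N(-D))$. This bundle
has degree $3$ in the elliptic case and $2$ in the rational case. The sequence
\[
0\to MN^{-1}\to LM\oplus M^2\xrightarrow{(v,u)}LM^2N\to0
\]
is exact and $H^1(MN^{-1})=0$. So there are $b'_\beta\in A\otimes B$ and
$q'_\beta\in\Sym^2B$ with $b'_\beta v+q'_\beta u=w'_\beta$ on $C$. Then
$Q'_\beta:=q'_\beta+b'_\beta$ satisfies $\phi(Q'_\beta)=uw'_\beta$, and
therefore vanishes on $X_{12}$. If a linear combination of $q_1',q_2'$ is zero,
the same combination of $b_1',b_2'$ lies in $P$, so that of $w_1',w_2'$ is
zero. Hence $q_1',q_2'$ are linearly independent.

Put $\cQ=\langle q_\alpha\rangle$ and $\cQ'=\langle q'_\beta\rangle$. The
$Q_\alpha$, the $Q'_\beta$ and a basis $(P_\gamma)$ of $P$ form a basis of
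$U(\cQ,\cQ',X_{12})$. An element of $\Syz^\circ$ is a relation
\begin{equation}\label{eq:rel}
\sum_\alpha\lambda_\alpha Q_\alpha+\sum_\beta\lambda'_\beta Q'_\beta
+\sum_\gamma\nu_\gamma P_\gamma=0,
\qquad\lambda_\alpha\in B,\ \lambda'_\beta\in A,\ \nu_\gamma\in V.
\end{equation}
Applying $\phi$ gives $\sum\lambda'_\beta w'_\beta=0$. The pencil trick and
\eqref{eq:D} yield $\lambda'_\beta=0$. Next we map the part of \eqref{eq:rel}
of bidegree $(2,1)$ to $H^0(L^2M)$ and find $\sum\lambda_\alpha w_\alpha=0$. In
the rational case this sum has one term. In the elliptic case the pencil trick
applies, since $H^0(ML^{-1})=0$. In both cases $\lambda_\alpha=0$.

It remains to see that $P$ has no syzygy with coefficients in $A$, and none
with coefficients in $B$. For general $\xi\in A^*$, the subspace $\ker\xi$ is a
base-point-free pencil or is one-dimensional, and
$\ker\xi\otimes B\to H^0(LM)$ is injective. So contraction with $\xi$ is
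injective on $P$. Evaluating a syzygy with coefficients in $A$ at such $\xi$
shows that its coefficients are zero. The same argument works for $B$, because
$H^0(LM^{-1})=0$. Hence all $\nu_\gamma$ vanish.
\end{proof}

\subsection{Three blocks}

Let $P_{ij}\subseteq V_i\otimes V_j$ be the space of bilinear forms vanishing
on $X_{ij}$. Its dimension is $3$, $2$ or $4-\tau$, according to the three
columns of the second table. In each case $|X_{ij}|$ exceeds the codimension
$(\dim V_i-1)(\dim V_j-1)$ of the Segre variety. A general subspace of
$(V_i\otimes V_j)^*$ of dimension $|X_{ij}|$ is therefore spanned by tensors of
rank one. Thus the $P_{ij}$ are general subspaces of their dimensions, chosen
independently of one another.

\begin{lemma}\label{lem:triples}
For distinct $i,j,l$, the sum map
\[
(P_{ij}\otimes V_l)\oplus(P_{il}\otimes V_j)\oplus(V_i\otimes P_{jl})
\longrightarrow V_i\otimes V_j\otimes V_l
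\]
is injective, unless two of the blocks have dimension $2$ and $\tau=2$. In that
case its kernel has dimension $2$.
\end{lemma}

\begin{proof}
We may assume $\dim V_i=3$ and $\dim V_j\leq\dim V_l$. Then
$\dim P_{ij}=\dim V_j$ and $\dim P_{il}=\dim V_l$. By semicontinuity it is
enough to exhibit one choice of the three subspaces.

Let $(y_a)$ and $(z_b)$ be bases of $V_j$ and $V_l$, and let
$\ell_a,\ell'_b\in V_i$ be general. Take
$P_{ij}=\langle\ell_a\otimes y_a\rangle$ and
$P_{il}=\langle\ell'_b\otimes z_b\rangle$. The first two summands map
isomorphically onto $\bigoplus_{a,b}\langle\ell_a,\ell'_b\rangle\otimes
y_a\otimes z_b$. The quotient by this subspace has one coordinate for each pair
$(a,b)$, given by evaluation at the point $p_{ab}=\{\ell_a=\ell'_b=0\}$ of the
plane $\Lambda_{\{i\}}$.

For a set $T$ of pairs put $u_T=\sum_{(a,b)\in T}y_a\otimes z_b$. If the points
indexed by $T$ are linearly independent, then $V_i\otimes u_T$ maps onto the
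$T$-coordinates of the quotient, and does so bijectively if $|T|=3$. We let
$P_{jl}$ be spanned by the $u_T$ for the following disjoint sets $T$:
\[
\begin{array}{c|l}
(\dim V_j,\dim V_l)&\text{sets }T\\\hline
(3,3)&\{11,22,33\},\ \{12,23,31\},\ \{13,21,32\}\\
(2,3)&\{11,12,23\},\ \{21,22,13\}\\
(2,2),\ \tau=3&\{11,12,21\}\\
(2,2),\ \tau=2&\{11,12,21\},\ \{22\}
\end{array}
\]
Each listed set indexes independent points, because the lines are general. The
sum map is injective in the first three rows. In the last row it is a
surjection from dimension $14$ to dimension $12$.
\end{proof}

\subsection{The filtration by blocks}

\begin{proposition}\label{prop:quadrics}
Property $\cP(n,2)$ holds for every $n\geq1$.
\end{proposition}

\begin{proof}
Let $X$ be the union of all $X_i$ and $X_{ij}$, and put $s=|X|$. We have
$|X_i|=\frac23\dim\Sym^2V_i$. We also have
$|X_{ij}|=\frac23\dim(V_i\otimes V_j)$, except for a pair of blocks of
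dimension $2$, where the right side is $\frac83$. By \eqref{eq:h},
$h(n,2)/n=\frac23\dim S_2$. Hence $s=h(n,2)/n$ if at most one block has
dimension $2$. Otherwise
\[
s=\frac{h(n,2)}n-\frac23\quad(\tau=2),\qquad
s=\frac{h(n,2)}n+\frac13\quad(\tau=3).
\]
So these are the sizes required in Lemma~\ref{lem:two}.

The blocks give an $\NN^m$-grading of $V\otimes S_2$. For $f\in\Syz_2(X)$, let
$f_J$ be the sum of the components of $f$ whose degree has support $J$. It is
zero if $|J|>3$. Restricting to the arrows in the blocks indexed by $J$ means
setting all other blocks equal to zero in both tensor factors. This turns $f$
into $\sum_{J'\subseteq J}f_{J'}$, a linear syzygy of the quadrics on
$\Lambda_J$ through $X\cap\Lambda_J$.

For $|J|=1$ we obtain $f_J=0$. For $|J|=2$ we then obtain that $f_J$ lies in
the space $\Syz^\circ(U)$ of Lemma~\ref{lem:pairs}.

Suppose that $f_J=0$ for all $|J|\leq2$. The component $f_{\{i,j,l\}}$ consists
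of three tensors, in $V_i\otimes V_jV_l$, $V_j\otimes V_iV_l$ and
$V_l\otimes V_iV_j$. Their sum in $V_i\otimes V_j\otimes V_l$ is zero. Evaluate
the second factor of $f$ at a point of $X_{jl}$. Only the first of these
tensors contributes to the $V_i$-component of the result, so it lies in
$V_i\otimes P_{jl}$. The same holds for the other two. Thus $f_{\{i,j,l\}}$
lies in the kernel of the map in Lemma~\ref{lem:triples}.

The two lemmas now give $\Syz_2(X)=0$, unless two blocks have dimension $2$ and
$\tau=2$. In that case $n=3m-3$, and one pair and $m-2$ triples contribute.
Therefore
\[
\dim\Syz_2(X)\leq2+2(m-2)=\tfrac23n=h(n,2)-ns.
\]
Lemma~\ref{lem:two} completes the proof.
\end{proof}

\section{Forms of higher degree}

\subsection{Stars of lines}

\begin{definition}
A \textsf{star} with $c$ lines, $1\leq c\leq n$, is a union
$\Sigma\subseteq\PP^n$ of $c$ lines through a common point that span a subspace
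of dimension $c$.
\end{definition}

All stars with $c$ lines are projectively equivalent. Taking coordinate lines,
we see that
\begin{equation}\label{eq:star}
\dim I(\Sigma)_e=\binom{n+e}{e}-ce-1.
\end{equation}

\begin{lemma}\label{lem:num}
Let $n\geq3$ and $e\geq2$. Put $\Delta=\binom{n+e}{e}/((e+1)(e+2))$, and let
$\varphi$ be the fractional part of $\binom{n+e-1}{e}/(e+1)$. Then
$n\Delta\geq(n-1)(1+\varphi)$.
\end{lemma}

\begin{proof}
We have $\Delta=(e+3)\cdots(e+n)/n!$. If $n=3$, then $n\Delta=(e+3)/2$, while
$\varphi=0$ for even $e$ and $\varphi=\frac12$ for odd $e$. If $n=4$ and $e=2$,
then $n\Delta=5$ and $\varphi=\frac13$. If $n=4$ and $e\geq3$, then
$n\Delta\geq7$. If $n\geq5$, then $n\Delta\geq n(n+1)(n+2)/24\geq2(n-1)$. The
inequality follows in each case.
\end{proof}

\begin{proposition}\label{prop:star}
Let $n\geq3$, and assume $\cP(n-1,e)$ for all $e\geq2$. Let $\Sigma$ be a star
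with $c\leq n-1$ lines, let $e\geq2$, and let $w$ be an integer with
\[
0\leq w<\frac1{e+2}\binom{n+e}{e}.
\]
Then $w\leq\dim I(\Sigma)_e$, and a general set $Y$ of $\dim I(\Sigma)_e-w$
points satisfies $\Syz_e(\Sigma\cup Y)=0$.
\end{proposition}

\begin{proof}
We use induction on $e$. By semicontinuity one set $Y$ of the stated size
suffices. We may assume that the common point of the lines is not in $H$, so
$\Sigma\cap H$ consists of $c$ independent points. Put
\[
N=\binom{n+e-1}{e},\qquad N'=\binom{n+e-1}{e-1},\qquad\text{so that }eN=nN',
\]
and
\[
m=\min\Bigl\{w,\Bigl\lfloor\frac N{e+1}\Bigr\rfloor\Bigr\},\qquad
w'=w-m,\qquad t=N-m-c.
\]
We claim that
\begin{equation}\label{eq:claim}
nw'\leq t,\qquad w'<\frac{N'}{e+1},\qquad w'\leq1\ \text{ if }e=2.
\end{equation}
If $w'=0$, this follows from $N-m\geq eN/(e+1)\geq n(n+1)/3\geq c$. If $w'>0$,
then $m=N/(e+1)-\varphi$ in the notation of Lemma~\ref{lem:num}. The hypothesis
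on $w$ reads $w<(N+N')/(e+1)-\Delta$, so
\begin{equation}\label{eq:wprime}
w'<\frac{N'}{e+1}-\Delta+\varphi.
\end{equation}
Lemma~\ref{lem:num} now gives
\[
nw'<\frac{eN}{e+1}-n\Delta+n\varphi
\leq\frac{eN}{e+1}+\varphi-(n-1)\leq t
=\frac{nN'}{e+1}+\varphi-c<\frac{nN'}{e+1}.
\]
For $e=2$ the right side of \eqref{eq:wprime} is $(n+1)(6-n)/24+\varphi<2$.
This proves \eqref{eq:claim}.

Choose a general set $Y'\subseteq\PP^n\setminus H$ of $\dim I(\Sigma)_{e-1}-w'$
points. This number is non-negative, and $\Syz_{e-1}(\Sigma\cup Y')=0$. For
$e\geq3$ both facts follow from \eqref{eq:claim} and the inductive hypothesis.
For $e=2$ they hold because $w'\leq1\leq n-c=\dim I(\Sigma)_1$, and a single
form has no syzygy. The space $W'=I(\Sigma\cup Y')_{e-1}$ has dimension $w'$.

Next choose a general set $Y_0\subseteq H$ of $t$ points, and let
$T=(\Sigma\cap H)\cup Y_0$. Independent $c$-tuples in $H$ are projectively
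equivalent, so $T$ is a general set of
\[
N-m\geq\frac{eN}{e+1}=\frac{h(n-1,e)}{n-1}
\]
points of $H$. Hence $\Syz^H_e(T)=0$ by $\cP(n-1,e)$. By
Lemma~\ref{lem:restrict}$(b)$ and $t\geq nw'$ we have $K(W',Y_0)=0$. Part $(a)$
of that lemma gives $\Syz_e(\Sigma\cup Y_0\cup Y')=0$. Finally, \eqref{eq:star}
shows that $|Y_0|+|Y'|=\dim I(\Sigma)_e-w$.
\end{proof}

\subsection{The inductive step}\label{sec:setup}

For the rest of this section let $n\geq2$ and $d\geq3$. We assume $\cP(n,d-1)$,
and $\cP(n-1,e)$ for all $e\geq2$. Fix one of the values $s$ in
Lemma~\ref{lem:two}, and put
\[
\eps=h(n,d)-ns,\qquad N=\binom{n+d-1}{d-1}.
\]
Then $|\eps|<n$. Our task is to find $s$ points $X$ with
$\dim\Syz_d(X)\leq\max\{0,\eps\}$. Write
\[
h(n-1,d)=(n-1)t+b,\quad 0\leq b\leq n-2,\qquad\text{and put}\quad w=N-s+t.
\]
By \eqref{eq:h} we have $h(n-1,d)/(n-1)=nN/(d+1)$, and $N\geq d+1$. Together
with the second identity in \eqref{eq:h}, this gives
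\begin{equation}\label{eq:count}
\boxed{\;nw=t+\eps-b,\qquad n\leq t\leq\frac{nN}{d+1}.\;}
\end{equation}
In particular $nw>-n$, so $w\geq0$.

\subsection{The case $b=0$ or $\eps\geq b$}

\begin{proposition}\label{prop:easy}
If $b=0$ or $\eps\geq b$, there is a set $X$ of $s$ points with
$\dim\Syz_d(X)\leq\max\{0,\eps\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:count}, $w<N/(d+1)+1$. We claim that $w\leq N/d$. If $n=2$, then
$N=d(d+1)/2$, and $w<d/2+1$ implies $w\leq(d+1)/2$. If $n\geq3$, then
$N\geq\binom{d+2}3\geq d^2$, and hence $w\leq(N+d)/(d+1)\leq N/d$.

Let $Y\subseteq\PP^n\setminus H$ be a general set of $s-t=N-w$ points. Then
$W=I(Y)_{d-1}$ has dimension $w$. Since $|Y|\geq\frac{d-1}dN=h(n,d-1)/n$,
property $\cP(n,d-1)$ gives $\Syz_{d-1}(Y)=0$. Let $T\subseteq H$ be a general
set of $t$ points. Lemma~\ref{lem:restrict} and $\cP(n-1,d)$ yield
\[
\dim\Syz_d(T\cup Y)\leq b+\max\{0,nw-t\}=b+\max\{0,\eps-b\}=\max\{0,\eps\}.
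\qedhere
\]
\end{proof}

\subsection{The case $b\geq1$ and $\eps<b$}

Here $n\geq3$. We place $t$ points on $H$ and let one further point approach
$H$. We identify $z\in k^n$ with the linear form $\ell_z=\sum_{i\geq1} z_ix_i$
on $H$.

For $(p,p_1,\dots,p_t)\in H^{t+1}$ put $T=\{p_1,\dots,p_t\}$ and
$Z=\Syz^H_d(T)$. Let $Z_p\subseteq k^n$ be the space of values of the elements
of $Z$ at a vector representing $p$.

\begin{lemma}\label{lem:symmetry}
A general tuple $(p,p_1,\dots,p_t)\in H^{t+1}$ has the following properties.
\begin{enumerate}
\item $\dim Z=b$, and evaluation at $p$ is an isomorphism $Z\to Z_p$.
\item If $z\in Z_p$ and $\ell_z$ vanishes at $p_1,\dots,p_b$, then $z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $(a)$ is $\cP(n-1,d)$ for $t$ and for $t+1$ points. Consider the dense
open set of tuples for which $(a)$ holds and $T$ spans $H$; here we use
$t\geq n$. It is irreducible and invariant under permutations of
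$p_1,\dots,p_t$. On it the spaces $Z_p$ form a vector bundle of rank $b$, so
$(b)$ is an open condition.

For a tuple in this set, evaluation at the points of $T$ is injective on the
$b$-dimensional space $\{\ell_z\mid z\in Z_p\}$. It remains injective on some
$b$ of these points. Permuting the $p_i$ does not change $Z_p$, so $(b)$ holds
for a suitable reordering. The open condition $(b)$ is therefore non-empty, and
hence holds for a general tuple.
\end{proof}

The next lemma is a special case of the differential Horace method. We include
its proof.

\begin{lemma}\label{lem:diff}
Assume Lemma~\ref{lem:symmetry}$(a)$ holds for $(p,p_1,\dots,p_t)$. Let
$Y\subseteq\PP^n\setminus H$ be finite and $W=I(Y)_{d-1}$. Then there is a
point $p'\notin T\cup Y$ with
\[
\dim\Syz_d(T\cup Y\cup\{p'\})\leq\dim\{g\in K(W,T)\mid g(p)\in Z_p\}.
\]
\end{lemma}

\begin{proof}
Represent $p$ by $(0,\hat p)$ with $\hat p\in k^n$, and let
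$E=\Syz_d(T\cup Y)$. Evaluation at $(\lambda,\hat p)$ defines a
$k[\lambda]$-linear map $E[\lambda]\to k[\lambda]^{n+1}$. Its kernel $E'$ is a
direct summand of $E[\lambda]$. The rank of $E'$ equals
$\dim\Syz_d(T\cup Y\cup\{p'\})$ for $p'=(\lambda:\hat p)$ and general
$\lambda\in k$. It also equals the dimension of the space of constant terms of
elements of $E'$.

Let $f+\lambda f'+\dots\in E'$. Then $f(p)=0$, so $\bar f\in Z$ vanishes at
$p$, and thus $\bar f=0$. By Lemma~\ref{lem:restrict}$(a)$, $f$ is determined
by an element $g\in K(W,T)$ with $f_i=x_0g_i$ for $i\geq1$. The coefficient of
$\lambda$ in the $i$-th component of the evaluation is $g_i(p)+f'_i(p)$. It is
zero, so $g(p)=-\bar f'(p)\in Z_p$.
\end{proof}

\begin{proposition}\label{prop:hard}
If $b\geq1$ and $\eps<b$, there is a set $X$ of $s$ points with
$\dim\Syz_d(X)\leq\max\{0,\eps\}$.
\end{proposition}

\begin{proof}
We make three choices, in the following order.

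First choose general points $p,p_1,\dots,p_b\in H$. They are independent, since
$c:=b+1\leq n-1$. Moreover, general $p_{b+1},\dots,p_t$ complete them to a
tuple as in Lemma~\ref{lem:symmetry}. Let $\Sigma$ be the star of the $c$ lines
joining these points to a point $o\notin H$.

Second, we choose the points outside $H$. Since $\eps<b$, \eqref{eq:count}
gives $0\leq w<N/(d+1)$. Proposition~\ref{prop:star} with $e=d-1$ provides a
general set $Y_2\subseteq\PP^n\setminus(H\cup\Sigma)$ of $N-c(d-1)-1-w$ points
such that
\[
W_0:=I(\Sigma\cup Y_2)_{d-1}\ \text{ has dimension }w,\qquad
\Syz_{d-1}(\Sigma\cup Y_2)=0.
\]
Let $Y_1$ consist of $d-1$ distinct points on each line of $\Sigma$, different
from $o$ and not on $H$. Put $Y=Y_1\cup Y_2$ and $W=I(Y)_{d-1}$. Then
$|Y|=N-1-w=s-t-1$, so $\dim W\geq w+1$.

An element of $W$ that vanishes at $o$ has $d$ zeros on each line of $\Sigma$,
and therefore lies in $W_0$. It follows that $W=W_0\oplus kF$ with $F(o)\neq0$.
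On each line of $\Sigma$, the $d-1$ zeros of $F$ are the points of $Y_1$. Thus
$F$ vanishes at none of $p,p_1,\dots,p_b$, whereas $W_0$ vanishes at all of
them.

Third, choose general points $p_{b+1},\dots,p_t\in H$, and let
$T=\{p_1,\dots,p_t\}$. The conclusions of Lemma~\ref{lem:symmetry} hold. So
does Lemma~\ref{lem:restrict}$(b)$ for $\Sigma\cup Y_2$, which was fixed before
these points were chosen:
\begin{equation}\label{eq:K}
\dim K(W_0,\{p_{b+1},\dots,p_t\})=\max\{0,nw-(t-b)\}=\max\{0,\eps\}.
\end{equation}

Now let $g\in K(W,T)$ with $g(p)\in Z_p$. Write $g=Fz+g^0$ with $z\in k^n$ and
$g^0\in W_0^n$. From $g(p)=F(p)z$ we get $z\in Z_p$. For $i\leq b$ we have
\[
0=\mu(g)(p_i)=F(p_i)\,\ell_z(p_i).
\]
Lemma~\ref{lem:symmetry}$(b)$ forces $z=0$. Hence $g$ lies in the space in
\eqref{eq:K}. By Lemma~\ref{lem:diff}, a suitable set $X=T\cup Y\cup\{p'\}$ of
$s$ points has the required property.
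\end{proof}

\begin{remark}
This inductive step is not available for $d=2$. The space $W$ would consist of
about $(n+1)/3$ linear forms, and any two independent linear forms have a
Koszul syzygy. This is why quadrics need the separate argument of Section 2.
\end{remark}

\section{The main results}

\begin{theorem}\label{thm:main}
Let $n\geq1$, $d\geq2$ and $s\geq0$. Let $I$ be the ideal of a general set
$X\subseteq\PP^n$ of $s$ points.
\begin{enumerate}
\item $\dim\Syz_d(X)=\max\{0,\,d\binom{n+d}{d+1}-ns\}$.
\item The map $S_1\otimes I_d\to I_{d+1}$ has maximal rank.
\item The map $H^0(\Omega_{\PP^n}(d+1))\to H^0(\Omega_{\PP^n}(d+1)|_X)$ has
maximal rank.
\end{enumerate}
\end{theorem}

\begin{proof}
$(a)$ We prove $\cP(n,d)$ by induction on $n$ and, for fixed $n$, by induction
on $d$. The case $n=1$ was noted after Lemma~\ref{lem:two}, and the case $d=2$
is Proposition~\ref{prop:quadrics}. For $n\geq2$ and $d\geq3$ the assumptions
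of Section~\ref{sec:setup} hold by induction. Propositions~\ref{prop:easy} and
\ref{prop:hard} cover all cases, and Lemma~\ref{lem:two} gives $\cP(n,d)$.

$(b)$ If $s>\binom{n+d}d$, then $I_d=0$. Otherwise $X$ imposes independent
conditions in degrees $d$ and $d+1$, so
\[
\dim(S_1\otimes I_d)-\dim I_{d+1}=h(n,d)-ns.
\]
Now apply $(a)$.

$(c)$ The Euler sequence identifies the source with $\Syz_d(\emptyset)$ and the
kernel with $\Syz_d(X)$. The target has dimension $ns$.
\end{proof}

For $s\geq n+1$ we have $I_0=I_1=0$, so part $(b)$ is the Ideal Generation
Conjecture.

\begin{corollary}\label{cor:gens}
Let $I$ be the ideal of $s\geq n+1$ general points of $\PP^n$, and let $d$ be
minimal with $s<\binom{n+d}{d}$.
\begin{enumerate}
\item The ideal $I$ is minimally generated by $\binom{n+d}d-s$ forms of degree
$d$ and $\max\{0,\,ns-d\binom{n+d}{d+1}\}$ forms of degree $d+1$.
\item It is generated in degree $d$ if and only if
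$s\leq\frac d{d+1}\binom{n+d}d$.
\item It is generated by quadrics if and only if $3s\leq(n+1)(n+2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $d\geq2$ and $I_{d-1}=0$. The points impose independent conditions in
degree $d$, so $I$ is $(d+1)$-regular and is generated in degrees $d$ and
$d+1$. The number of generators of degree $d+1$ is $\dim I_{d+1}/S_1I_d$, which
Theorem~\ref{thm:main} determines. This proves $(a)$. Parts $(b)$ and $(c)$
follow from \eqref{eq:h}.
\end{proof}

\begin{remark}
The hypothesis $d\geq2$ in Theorem~\ref{thm:main} is necessary. The ideal of
two points of $\PP^3$ is generated by two linear forms and a quadric. For it,
$S_1\otimes I_1\to I_2$ is neither injective nor surjective.
\end{remark}

\section{Artinian reductions}

Hochster and Laksov \cite{HL} proved that general forms of one degree have the
expected number of linear syzygies. We show that this number is already
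attained by ideals that deform to reduced points. Let
$\mathfrak m=(x_1,\dots,x_n)\subseteq\bar S=k[x_1,\dots,x_n]$.

\begin{corollary}
Let $d\geq2$ and $0\leq m\leq\dim\bar S_d$. There is a subspace
$U\subseteq\bar S_d$ of dimension $m$ such that $\bar S_1\otimes
U\to\bar S_{d+1}$ has maximal rank and $\bar S/((U)+\mathfrak m^{d+1})$ is
smoothable.
\end{corollary}

\begin{proof}
Let $I$ be the ideal of $s=\binom{n+d}d-m$ general points outside $H$, and let
$\bar I$ be its image in $\bar S$. Then $I\cap x_0S=x_0I$ and $I_{d-1}=0$.
Counting dimensions shows that $U=\bar I_d$ has dimension $m$ and that
$\bar I=(U)+\mathfrak m^{d+1}$. The algebra $S/I$ is flat over $k[x_0]$. Its
fibre over $0$ is $\bar S/\bar I$, and its other fibres are reduced. Finally,
$\bar S_{d+1}/\bar S_1U\cong I_{d+1}/S_1I_d$. By Theorem~\ref{thm:main} this
space has dimension
\[
\max\{0,\,ns-h(n,d)\}=\max\{0,\,\dim\bar S_{d+1}-nm\}.\qedhere
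\]
\end{proof}

\end{document}
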